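\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm,paralist,booktabs}
\usepackage[mathscr]{euscript}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\EE{\mathbb E}
\newcommand\K{\mathscr K}
\newcommand\PP{\mathscr P}
\newcommand\BB{\mathscr B}
\newcommand\Tv{\mathrm{Tv}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[The number of Tverberg partitions]{The number of Tverberg partitions up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to a conjecture of Sierksma, the number $\Tv(a)$ of unordered Tverberg partitions of an affine map $a\colon\Delta_{(d+1)(r-1)}\longrightarrow\R^d$ is never below $((r-1)!)^d$. The best lower bound so far misses this value by a factor $\exp(Cdr)$. We prove that in each fixed dimension the conjectured value is correct up to a factor polynomial in $r$: for every integer $r\geq2$,
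\[
\Tv(a)\ \geq\ ((r-1)!)^d\,r^{-C_d}.
\]
A second bound is uniform in the dimension and loses at most $\exp(Cd\,r^{0.525}\log r)$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In 1966 Tverberg~\cite{Tverberg} extended Radon's theorem from two parts to any number of parts. The survey~\cite{BS} describes the developments in convexity and topology which followed. In terms of affine maps the result reads as follows.

\begin{theorem}\label{th:Tverberg}
For integers $r\geq2$ and $d\geq1$ put $N:=(d+1)(r-1)$. Every affine map $a\colon\Delta_N\longrightarrow\R^d$ of the $N$-simplex admits pairwise disjoint faces $F_1,\dots,F_r$ whose images share a point.
\end{theorem}

Such a set $\{F_1,\dots,F_r\}$ is an (unordered) \emph{Tverberg partition} of $a$. We write $\Tv(a)$ for their number and $\Tv_r(d)$ for the minimum of $\Tv(a)$ over all affine maps. If $r-1$ points are placed near each vertex of a $d$-simplex and one more point at its centre, there are $((r-1)!)^d$ Tverberg partitions. In 1979 Sierksma~\cite{Sierksma} proposed that no configuration has fewer.

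\begin{conjecture}[Sierksma]\label{conj}
$\Tv_r(d)=((r-1)!)^d$ for all $r\geq2$ and $d\geq1$.
\end{conjecture}

Lower bounds exponential in $d$ were found by Vu\v ci\'c and \v Zivaljevi\'c~\cite{VZ} for primes $r$ and by Hell~\cite{Hell07} for prime powers. M.~Blagojevi\'c and P.~Blagojevi\'c~\cite[Thm.\,1.4]{BB} removed the arithmetic restriction.

\begin{theorem}\label{th:BB}
If $r=mq+s\geq3$ with a prime power $q=p^\alpha$, $m\geq1$ and $s\geq0$, then
\[
\Tv_r(d)\ \geq\ \frac q{r!}\Big(\frac q{\alpha+1}\Big)^{\lceil(r-1-2s)(d+1)/2\rceil}.
\]
\end{theorem}

On the logarithmic scale this is about one half of the conjectured value. Two further lines of work should be mentioned.
\begin{compactitem}[\quad --]
\item The recent preprint~\cite{Asym} proves $\Tv_r(d)\geq((r-1)!)^d\exp(-Cdr)$ with an absolute constant $C$. To our knowledge this is the strongest general bound in the literature.
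\item The conjecture is true for $(d,r)=(2,3)$ by Hell~\cite{Hell08}, see also Sober\'on~\cite{Soberon}. A computer-assisted proof by Na for $(d,r)=(3,3)$ is reported in~\cite{Asym}.
\end{compactitem}

\medskip
Our main result replaces the exponential loss by a polynomial one, in every fixed dimension and for every number of parts.

\begin{theorem}\label{th:main}
For every $d\geq1$ there is a constant $C_d$ such that, for all integers $r\geq2$, every affine map $a\colon\Delta_{(d+1)(r-1)}\longrightarrow\R^d$ satisfies
\[
\Tv(a)\ \geq\ ((r-1)!)^d\,r^{-C_d}.
\]
Thus $\log\Tv_r(d)=d\log\,(r-1)!+O_d(\log r)$.
\end{theorem}

The second result is explicit, and it is meaningful also when $r$ is fixed and $d$ grows. Let
\[
\kappa_q:=q\,(1-1/q)^{q-1}\ \geq\ \max\{1,\,q/\mathrm e\}.
\]

\begin{theorem}\label{th:uniform}
Let $d\geq1$ and $r=q+s$, where $q$ is a prime power and $s\geq0$. Then
\[
\Tv_r(d)\ \geq\ \frac{s!}{r!}\,\kappa_q^{\,(d+1)(q-1)+1}.
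\]
\end{theorem}

By Baker, Harman and Pintz~\cite{BHP}, the interval $[x-x^{0.525},x]$ contains a prime for all large $x$. So the loss $\exp(Cdr)$ of~\cite{Asym} becomes $\exp(d\cdot o(r))$, simultaneously for all $d$.

\begin{corollary}\label{cor}
Let $r\geq2$, let $q$ be the largest prime power not exceeding $r$, and let $s=r-q$. With an absolute constant $C$ we have, for all $d\geq1$,
\[
\Tv_r(d)\ \geq\ ((r-1)!)^d\,r^{-(s+1)(d+1)}\ \geq\ ((r-1)!)^d\exp(-Cd\,r^{0.525}\log r).
\]
Moreover, $\liminf_{d\to\infty}\Tv_r(d)^{1/d}\geq\kappa_q^{\,q-1}\geq(r-1)!\,r^{-s-1/2}$.
\end{corollary}

Table~\ref{tab} compares this growth rate with the best rate which Theorem~\ref{th:BB} provides.

\begin{table}[ht]
\small
\begin{tabular}{@{}lccccc@{}}
\toprule
$r$&$6$&$10$&$12$&$20$&$30$\\
\midrule
Theorem~\ref{th:BB}&$3.95$&$61.8$&$2146$&$2.0\cdot10^{8}$&$4.8\cdot10^{15}$\\
Corollary~\ref{cor}&$17.6$&$2.3\cdot10^{4}$&$1.9\cdot10^{6}$&$2.6\cdot10^{15}$&$1.0\cdot10^{29}$\\
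$(r-1)!$&$120$&$3.6\cdot10^{5}$&$4.0\cdot10^{7}$&$1.2\cdot10^{17}$&$8.8\cdot10^{30}$\\
\bottomrule
\end{tabular}\vspace{5pt}
\caption{\small Rounded growth rates in $d$ for some $r$ which are not prime powers.}
\label{tab}
\end{table}

We do not settle Conjecture~\ref{conj}: the factor $r^{C_d}$ remains, and we have not optimised $C_d$.

\medskip
As in~\cite{BB}, we let a group permute $q$ of the $r$ labels and fix the other $s$, and we find Tverberg partitions with an Euler class. Two ingredients are added. The first is an avoidance criterion, Theorem~\ref{th:avoid}, which produces equivariant maps missing any sufficiently small family of faces. It comes from a Morse index estimate, in the spirit of Andreotti and Frankel~\cite{AF}. The function we use and the constant $\kappa_q$ are borrowed from Schrijver's permanent inequality~\cite{Schrijver} and its interpretation through the Bethe approximation by Gurvits~\cite{Gurvits} and Vontobel~\cite{Vontobel}. This ingredient suffices for Theorem~\ref{th:uniform}, where the $s$ fixed labels contribute nothing to the growth rate.

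The second ingredient recovers their contribution. We give these labels random disjoint simplices around a moving point of $\R^d$. For an affine map such configurations form a complex with convex cells, and cellular approximation in this complex lets us complete one of them to many Tverberg partitions without any additional vertex.

Section~\ref{sec:test} contains the test map and a Borsuk--Ulam lemma with parameters. The avoidance criterion is established in Section~\ref{sec:avoid}, and the random simplices are studied in Section~\ref{sec:random}. The results above are proved in Section~\ref{sec:proofs}.

\section{The test map and a Borsuk--Ulam lemma with parameters}\label{sec:test}

From now on $k:=d+1$ and $r=q+s$ with $q=p^\alpha$ a prime power. Let $X$ be the vertex set of $\Delta_N$; faces are identified with subsets of $X$. We put $M:=k(q-1)$, so that $|X|=M+1+sk$.

\subsection{General position}
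We always assume that any $k$ vertices have affinely independent images, and that
\begin{equation}\label{eq:gp}
\sum_i(k-|F_i|)\leq d
\end{equation}
for every family of pairwise disjoint faces $F_i$ with $|F_i|\leq k$ whose images share a point. By a dimension count such maps are dense. A Tverberg partition survives passage to a limit of maps, so it is enough to prove our bounds under this assumption; compare~\cite[Sec.\,1]{BB}.

By Carath\'eodory's theorem the faces of a Tverberg partition can be shrunk to at most $k$ vertices each, and by~\eqref{eq:gp} they then still cover $rk-d=|X|$ vertices. Hence every Tverberg partition covers $X$, has no face with more than $k$ vertices, and has at most $d$ faces with fewer.

\subsection{The test map}
Let $G:=(\Z/p)^\alpha$ serve as a set of $q$ labels. For $L\subseteq X$ let $\K_L:=G^{*L}$ be the complex on $L\times G$ whose faces $J$ contain at most one pair $(j,g)$ for each $j$. Thus a face is a $G$-indexed tuple of disjoint subsets of $L$, and $G$ acts by translating the labels. Put $\widehat a(j):=(1,a(j))\in\R^k$, and for a vector $\lambda=(\lambda_{j,g})$ define
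\[
v_g(\lambda):=\sum_j\lambda_{j,g}\,\widehat a(j),\qquad \bar v:=\frac1q\sum_gv_g,\qquad A:=(v_g-\bar v)_{g\in G}.
\]
The map $A$ is equivariant and takes values in the $M$-dimensional representation $W$ of tuples in $(\R^k)^G$ with sum zero. If $\lambda\in\K_X$ and $A(\lambda)=0$, then the $q$ faces given by $\supp\lambda$ are non-empty, and all their images contain $z(\lambda):=\sum_{j,g}\lambda_{j,g}\,a(j)$.

\subsection{Zeros of equivariant maps}
Let $E:=G^{*(M+1)}$, a free $(M-1)$-connected $G$-complex of dimension $M$. A representation of $G$ without non-zero fixed vectors is $\FF_p$-orientable and has non-zero Euler class in $H^*(\mathrm BG;\FF_p)$; see~\cite[Sec.\,3.2]{BB}. Since $H^M(\mathrm BG;\FF_p)\to H^M(E/G;\FF_p)$ is injective, the bundle $E\times_GW\to E/G$ has Euler class $e(W)\neq0$.

\begin{lemma}\label{lem:BU}
Let $m\geq0$, let $D\subseteq\R^m$ be an $m$-dimensional convex polytope, and let $u\colon\partial D\to\R^m\setminus\{0\}$ have degree one. Let $\Phi=(\Phi_1,\Phi_2)\colon E\times D\to W\oplus\R^m$ be continuous and equivariant, where $G$ acts trivially on $D$ and $\R^m$. Suppose that there is no $(x,y)\in E\times\partial D$ at which $\Phi_1=0$ and $\Phi_2$ is a negative multiple of $u(y)$. Then $\Phi$ has a zero.
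\end{lemma}

\begin{proof}
Suppose it has none. The homotopy $(\Phi_1,(1-t)\Phi_2+tu)$ has no zeros on $E\times\partial D$. After inserting it in a collar we may assume that $\Phi_2=u$ there. On $Y:=E/G\times D$ the map $\Phi_1$ is a section of a bundle with Euler class $e(W)\times1$, so this class comes from $H^M(Y,\{\Phi_1\neq0\})$. If $o$ generates $H^m(D,\partial D)$, then $1\times o$ comes from $H^m(Y,\{\Phi_2\neq0\})$, because $u$ has degree one. The two open sets cover $Y$, so the product $e(W)\times o$ vanishes. This contradicts the K\"unneth formula.
\end{proof}

\section{Bethe functions and the avoidance criterion}\label{sec:avoid}

\subsection{Bethe functions}
Let $\Sigma$ be the simplex of probability vectors on $G$, with vertices $\delta_g$ and centre $\mu^*$. Put $\gamma:=1-\frac1{2|X|}$ and
\[
w_g(\mu):=\mu_g\prod_{h\neq g}(1-\mu_h)^{-\gamma}\qquad(\mu\in\Sigma,\ g\in G),
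\]
with the value $0$ when $\mu_g=0$. Since $\prod_{h\neq g}(1-\mu_h)\geq\mu_g$, we have
\begin{equation}\label{eq:w}
\mu_g\leq w_g(\mu)\leq\mu_g^{1-\gamma},\qquad\text{and also}\qquad w_g(\mu^*)\leq\kappa_q^{-1}.
\end{equation}
In particular $w_g$ is continuous. For $\emptyset\neq L\subseteq X$, a \emph{Bethe function} on $\Sigma^L$ is a function
\[
\Psi(\mu)=\sum_Jc_J\prod_{(j,g)\in J}w_g(\mu_j),\qquad c_J\geq0,
\]
where $J$ runs over all faces of $\K_L$, the empty one included.

\begin{lemma}\label{lem:index}
Suppose that all $c_J$ are positive and that no coordinate $\mu_j$ of $\mu\in\Sigma^L$ is a vertex of $\Sigma$. If $\mu$ is a critical point of the restriction of $\Psi$ to the open face of $\Sigma^L$ containing $\mu$, then the Hessian of this restriction has at least $|L|$ negative eigenvalues at $\mu$.
\end{lemma}

\begin{proof}
The tangent space of the face is $T=\bigoplus_jT_j$, where $T_j$ consists of the vectors on $S_j:=\supp\mu_j$ with sum zero. On $T_j$ consider the bilinear form
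\[
B_j(\xi,\eta):=\sum_{g\in S_j}b_{j,g}\,\xi_g\eta_g,\qquad b_{j,g}:=\frac1{\mu_{j,g}}-\frac\gamma{1-\mu_{j,g}},
\]
and let $B:=\bigoplus_jB_j$. In computations inside one factor we drop the index $j$.

\emph{Step 1: $B$ is positive definite.} This is the concavity of the Bethe entropy~\cite{Vontobel}. Let $\sum_g\eta_g=0$ and $S:=\sum_g\eta_g^2/\mu_g$. The Cauchy--Schwarz inequality gives
\[
\eta_g^2=\Big(\sum_{h\neq g}\eta_h\Big)^2\leq(1-\mu_g)\Big(S-\frac{\eta_g^2}{\mu_g}\Big),
\]
that is, $\eta_g^2/(1-\mu_g)\leq\mu_gS$. Summing over $g$ shows $B_j(\eta,\eta)\geq(1-\gamma)S$.

\emph{Step 2: the derivatives.} From $\gamma/(1-\mu_h)=1+\gamma-\mu_hb_h$ we obtain
\[
\partial_\eta\log w_g=b_g\eta_g+\sum_h\frac{\gamma\,\eta_h}{1-\mu_h}=B_j(\delta_g-\mu,\eta).
\]
Choose a random face $J$ with probability proportional to its term in $\Psi(\mu)$. Define $V\in T$ by $V_j:=\delta_g-\mu_j$ if $(j,g)\in J$, and by $V_j:=0$ if $J$ does not label $j$. Let $m_j>0$ be the probability that $J$ labels $j$. Then $\partial_\eta\Psi/\Psi=B(\EE V,\eta)$, so $\EE V=0$ at a critical point. In other words, conditionally on $j$ being labelled, its label has distribution $\mu_j$. Now differentiate again. The terms containing derivatives of the $b_{j,g}$ are linear in $\EE V$ and vanish, which leaves
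\begin{equation}\label{eq:hessian}
\partial_\eta^2\Psi/\Psi=\EE\big[B(V,\eta)^2\big]-\sum_jm_jB_j(\eta_j,\eta_j).
\end{equation}

\emph{Step 3: the trace.} With respect to the scalar product $\bigoplus_jm_jB_j$, the first form on the right of~\eqref{eq:hessian} has non-negative eigenvalues, whose sum is
\[
\sum_j\frac{\EE B_j(V_j,V_j)}{m_j}=\sum_j\sum_{g\in S_j}b_{j,g}\,\mu_{j,g}(1-\mu_{j,g})=\sum_j(|S_j|-1-\gamma)=\dim T-\gamma|L|.
\]
Hence at least $\gamma|L|>|L|-1$ of them are smaller than $1$.
\end{proof}

\subsection{Sublevel sets}
The index estimate has the following topological consequence.

\begin{lemma}\label{lem:connected}
Let $\Psi$ be a Bethe function on $\Sigma^L$, let $U:=\{\Psi<\theta\}$, and let $U'\subseteq U$ consist of the points with at least one coordinate at a vertex of $\Sigma$. For $0\leq m<|L|$, every continuous map $f\colon(\mathbb D^m,\partial\mathbb D^m)\to(U,U')$ of the $m$-disc is homotopic in $U$, relative to $\partial\mathbb D^m$, to a map into $U'$.
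\end{lemma}

\begin{proof}
By the compression criterion~\cite[Sec.\,4.1]{Hatcher}, a homotopy through maps of pairs is enough. Increasing the coefficients slightly, we may assume that all $c_J>0$ and that $\Psi\circ f<\theta-3\varepsilon$ for some $\varepsilon>0$.

As a function of a single coordinate, $\Psi=\Psi_0+\sum_h\Psi_hw_h(\mu_j)$, where the $\Psi_h$ lie between two positive constants. Consider a segment $\mu_j=(1-t)\delta_g+t\nu$ with $\nu\in\Sigma$, $\nu_g=0$ and $0<t<\frac14$. Along it $\frac{d}{dt}w_g\geq-2$, while $\frac d{dt}w_h\geq(1-\gamma)t^{-\gamma}\nu_h$ for $h\neq g$. Therefore $\frac d{dt}\Psi>0$ for all sufficiently small $t$, uniformly in the other data. Fix such a $t$. Let $\iota\colon\Sigma^L\to\Sigma^L$ be a continuous map which, in each factor, collapses every corner $\{\mu_g\geq1-t\}$ to its vertex and moves points by $O(t)$. We take $t$ so small that $\Psi$ varies by less than $\varepsilon$ on every segment $[\mu,\iota(\mu)]$.

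Substitute $\mu_{j,g}=u_{j,g}^2$ with $u\in(S^{q-1})^L$, and lift $f$ by taking non-negative square roots. Near the compact set
\[
R:=\{u: u_{j,g}^2\leq1-t\ \text{for all }j,g\}
\]
the function $\Psi$ is smooth. Its negative gradient points strictly outwards along each piece of the boundary of $R$. By Lemma~\ref{lem:index}, applied to the product of coordinate subspheres through a critical point, its Hessian has at least $|L|$ negative eigenvalues at every critical point in $R$. Both properties survive $C^2$-small perturbations. So they hold for some Morse function $\widetilde\Psi$ with $|\widetilde\Psi-\Psi|<\varepsilon$ on $R$.

The points whose descending trajectories for $\widetilde\Psi$ never leave $R$ form a compact subset of the interior of $R$. It lies in the union of the stable manifolds, which have codimension at least $|L|>m$. After a small perturbation, which does not affect $\partial\mathbb D^m$, the lifted map misses this subset. Let each of its values flow until it is no longer in the interior of $R$. The time needed is continuous, since trajectories cross the boundary transversally. Throughout this deformation $\Psi<\theta-\varepsilon$.

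Projecting to $\Sigma^L$ and applying $\iota$ gives a homotopy of pairs in $U$ from $\iota\circ f$ to a map into $U'$. The linear homotopy from $f$ to $\iota\circ f$ is a homotopy of pairs as well.
\end{proof}

\subsection{The avoidance criterion}

\begin{theorem}[Avoidance criterion]\label{th:avoid}
Let $\BB$ be a $G$-invariant family of faces of $\K_X$ with $\sum_{J\in\BB}\kappa_q^{-|J|}<1$. Let $Z$ be a finite polytopal complex, and let sets $L(\tau)\subseteq X$ be assigned to its cells so that
\[
L(\tau')\subseteq L(\tau)\ \text{ for every face $\tau'$ of $\tau$},\qquad |L(\tau)|\geq M+1+\dim\tau.
\]
Then there is a continuous equivariant map $\Lambda\colon E\times Z\to\K_X$ with $\Lambda(E\times\tau)\subseteq\K_{L(\tau)}$ for all $\tau$, such that no value of $\Lambda$ has a member of $\BB$ inside its support.
\end{theorem}

\begin{proof}
Let $\Psi$ be the Bethe function on $\Sigma^X$ with $c_J=1$ for $J\in\BB$ and $c_J=0$ otherwise. It is $G$-invariant, and by~\eqref{eq:w} its value at the centre is less than $1$. Choose $\theta<1$ above this value. Regard $\Sigma^L$ as the subset of $\Sigma^X$ where $\mu_j=\mu^*$ for $j\notin L$. The restriction of $\Psi$ is again a Bethe function. The corresponding sets $U'_L\subseteq U_L$ of Lemma~\ref{lem:connected} are $G$-invariant and grow with $L$.

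We construct an equivariant homotopy $h_t\colon E\times Z\to\Sigma^X$ such that $h_0$ is the constant map to the centre, $h_t(E\times\tau)\subseteq U_{L(\tau)}$ and $h_1(E\times\tau)\subseteq U'_{L(\tau)}$. We proceed by induction on the dimension, treating one cell $\omega\subseteq E\times\tau$ from each of the free orbits of cells. On $(\omega\times0)\cup(\partial\omega\times[0,1])$ the map is already defined. This set is a disc of dimension at most $M+\dim\tau<|L(\tau)|$, mapped to $U_{L(\tau)}$ with its boundary in $U'_{L(\tau)}$. Lemma~\ref{lem:connected} gives the extension to $\omega\times[0,1]$.

Choose $\frac12<\beta<1$ with $\beta^{|X|}\geq\theta$. For $\mu=h_1(x,y)$ let $\Lambda(x,y)$ be the vector with entries $\max\{0,\mu_{j,g}-\beta\}$, divided by its sum. The sum is positive because some $\mu_j$ is a vertex, and for $y\in\tau$ the result lies in $\K_{L(\tau)}$. If its support contained some $J\in\BB$, then~\eqref{eq:w} would give $\Psi(\mu)\geq\beta^{|J|}\geq\theta$, which is false.
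\end{proof}

\section{Random packings of simplices}\label{sec:random}

In this section $d$ is fixed, $r$ is large, and all implied constants depend only on $d$. Using~\cite{BHP} we choose a prime $q$ with
\[
r^{3/5}\leq s=r-q\leq2r^{3/5}.
\]

\subsection{Simplices around deep points}
A \emph{simplex} will mean a $k$-element subset of $X$, and a \emph{packing} is a family of disjoint simplices. For $z\in\R^d$ let $H_z$ be the set of simplices whose images contain $z$, and let $H_z^\circ$ be the set of those whose images contain $z$ in the interior. The hyperplanes spanned by points of $a(X)$ divide $\R^d$ into $r^{O(1)}$ relatively open \emph{regions} of various dimensions, and $H_z$ and $H_z^\circ$ depend only on the region of $z$. By~\eqref{eq:gp} a packing in $H_z\setminus H_z^\circ$ has at most $d$ members. Hence some set $V_z$ of at most $dk$ vertices meets every member of $H_z\setminus H_z^\circ$.

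Let $D_h$ be the intersection of the images of all faces $Y$ with $|X\setminus Y|<h$. It is a convex polytope and a union of regions. We put
\[
D:=D_{r/2},\qquad Q:=D_q.
\]
A common point of the images of $q$ disjoint faces belongs to $Q$, so $Q\neq\emptyset$ by Theorem~\ref{th:Tverberg}. A \emph{chamber} is a $d$-dimensional region $\Gamma\subseteq D$; we write $H_\Gamma$ for $H_z$ with $z\in\Gamma$. It is a \emph{boundary chamber} if its closure meets $\partial D$.

\begin{lemma}\label{lem:geometry}\leavevmode
\begin{compactenum}[\rm(1)]
\item If $z\in D_h$ and $|X\setminus Y|\leq h-r/4$, then $Y$ contains $\Omega(r^k)$ members of $H_z^\circ$. In particular $Q$ lies in the interior of $D$.
\item If $\Gamma$ is a boundary chamber and $z\in Q$, then $|H_z^\circ\setminus H_\Gamma|=\Omega(r^k)$.
\item For every chamber $\Gamma$ and every $z\in\R^d$ we have $|H_z^\circ\setminus H_\Gamma|=O(|H_\Gamma\setminus H_z|)$.
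\end{compactenum}
\end{lemma}

\begin{proof}
(1) We follow B\'ar\'any~\cite{Barany}. By Carath\'eodory's theorem we can successively remove $\Omega(r)$ disjoint members of $H_z$ from $Y\setminus V_z$. By the colourful Carath\'eodory theorem any $k$ of them have a transversal in $H_z$. These transversals are distinct and avoid $V_z$.

(2) Take $z'\in\overline\Gamma\cap\partial D$. There is a face $Y$ with $|X\setminus Y|<r/2$ whose image does not have $z'$ in its interior. Then $Y\setminus V_{z'}$ contains no member of $H_{z'}\supseteq H_\Gamma$. Apply~(1) to this set.

(3) Let $\sigma\in H_z^\circ\setminus H_\Gamma$ and $\rho\in H_\Gamma$. Starting from $\sigma$ and placing the other vertices one at a time, triangulate the image of the face $\sigma\cup\rho$. The chamber $\Gamma$ lies in a simplex $\rho'\neq\sigma$ of this triangulation, and $\rho'\notin H_z$ since $z$ is interior to $\sigma$. Each $\rho'$ arises from $O(r^k)$ pairs $(\sigma,\rho)$, while $|H_\Gamma|=\Omega(r^k)$ by~(1).
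\end{proof}

\subsection{The greedy packings}
Put $t:=s+k(3d+1)$ and $b:=2(t-s)+d$. Note that $b$ depends only on $d$.

Give all simplices independent uniform marks in $[0,1]$. For a chamber $\Gamma$, scan $H_\Gamma$ in the order of increasing marks, and accept a simplex if it is disjoint from those accepted before. Let $\sigma_1,\sigma_2,\dots$ be the accepted simplices, let $Y_i:=X\setminus(\sigma_1\cup\dots\cup\sigma_i)$, and let $n_i=n_i(\Gamma)$ be the number of members of $H_\Gamma$ inside $Y_i$. By Lemma~\ref{lem:geometry}(1) we have $n_i=\Omega(r^k)$ for $i\leq t$, so the packing
\[
\pi(\Gamma):=\{\sigma_1,\dots,\sigma_t\}
\]
is defined. Permuting the marks of these $n_i$ simplices does not change $\sigma_1,\dots,\sigma_i$. Hence, given $\sigma_1,\dots,\sigma_i$, the simplex $\sigma_{i+1}$ is uniformly distributed among them.

\begin{lemma}\label{lem:random}
With probability tending to $1$ as $r\to\infty$, the following statements hold.
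\begin{compactenum}[\rm(1)]
\item For every $z\in D$, the packings $\pi(\Gamma)$ of all chambers with $z\in\overline\Gamma$ have at least $s+k$ members in common.
\item For every chamber $\Gamma$ and every $z\in\R^d$ with $|\pi(\Gamma)\setminus H_z|\leq b$, we have $|H_z^\circ\setminus H_\Gamma|=O(r^k\log r/s)$.
\item For every chamber and every $i\leq t$ we have $n_i/|Y_i|^k\geq n_t/|Y_t|^k-1/s$.
\end{compactenum}
\end{lemma}

\begin{proof}
(1) Call a simplex \emph{early} if its mark is at most $r^{2/3-k}$, and consider the components of the intersection graph of the early simplices. The expected number of connected quadruples is $O(r^{4k-3}r^{8/3-4k})=o(1)$. So we may assume that each component has at most three simplices. By Chernoff's inequality we may also assume that every $H_\Gamma$ has at least $3t$ early members. Each component meeting $H_\Gamma$ contains an accepted simplex, so $\pi(\Gamma)$ consists of early simplices.

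Whether an early simplex is accepted depends only on the members of $H_\Gamma$ in its component. If $z\in\overline\Gamma$, a simplex avoiding $V_z$ belongs to $H_\Gamma$ exactly when it belongs to $H_z^\circ$. Hence all chambers around $z$ accept the same simplices from the components avoiding $V_z$. The other components contain at most $3dk$ simplices. So the first $t-3dk=s+k$ simplices of this common list belong to all the packings.

(2) Call a simplex \emph{very early} if its mark is at most $p_0:=s/(2|X|^k)$. We may assume that there are at most $s$ very early simplices. Then a very early member of $H_\Gamma$ which meets no other very early simplex belongs to $\pi(\Gamma)$.

Let $K$ and $m$ be large constants. Suppose that $H_\Gamma\setminus H_z$ contains a family $\mathcal F$ of $\lceil Kr^k\log r/s\rceil$ simplices, and fix one such family. Except with probability $r^{-\Omega(K)}$, it has $\Omega(\log r)$ very early members. If $3m$ of them meet other very early simplices, then $m$ different components each contain an intersecting pair of very early simplices with one member in $\mathcal F$. This has probability at most
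\[
\big(|\mathcal F|\cdot O(r^{k-1})\,p_0^2\big)^m\leq r^{-m/3}.
\]
Outside these two events, $\pi(\Gamma)$ has more than $b$ members in $\mathcal F$. Choose $K$ and $m$ large enough for a union bound over all chambers and regions. Then $|\pi(\Gamma)\setminus H_z|\leq b$ forces $|H_\Gamma\setminus H_z|=O(r^k\log r/s)$, and Lemma~\ref{lem:geometry}(3) applies.

(3) Let $\deg$ denote degrees in the hypergraph of the $n_i$ members of $H_\Gamma$ inside $Y_i$. Two vertices lie in $O(r^{k-2})$ common simplices. So the conditional expectation of $n_i-n_{i+1}$ is at least
\[
\frac1{n_i}\sum_{j\in Y_i}\deg(j)^2-O(r^{k-2})\ \geq\ \frac{k^2n_i}{|Y_i|}-O(r^{k-2}).
\]
Moreover $|Y_{i+1}|^k\geq|Y_i|^k(1-k^2/|Y_i|)$. Thus the increments of $n_i/|Y_i|^k$ are $O(1/r)$ in absolute value, and their conditional expectations are at most $O(1/r^2)$. By Azuma's inequality, an increase by more than $1/s$ between steps $i$ and $t$ has probability $\exp(-\Omega(r^2/s^3))=\exp(-\Omega(r^{1/5}))$. A union bound completes the proof.
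\end{proof}

\subsection{Perfect matchings}
We need a version of Luria's bound~\cite[Thm.\,3.1]{Luria} with a logarithmic error term. The proof is his entropy argument, which goes back to Radhakrishnan~\cite{Radha}.

\begin{lemma}\label{lem:entropy}
Let $K$ be fixed and $m$ large. A $k$-uniform hypergraph on $km$ vertices with at least $(m!)^dm^{-K}$ perfect matchings has at least $m^k(1-O_{d,K}(\log m/m))$ edges.
\end{lemma}

\begin{proof}
Let $n$ be the larger of $m^k/2$ and the number of edges. Choose a perfect matching $P$ uniformly at random. Give the vertices independent uniform values $u_j\in[0,1]$, and reveal the edges $P_j\ni j$ of $P$ in the order of decreasing $u_j$. By the chain rule, the entropy of $P$ is at most $\sum_j\EE\log N_j$, where $N_j$ is the number of possibilities for $P_j$ when the turn of $j$ comes.

Fix $P$ and $u_j=u$. Then $N_j=1$ unless $j$ comes first in $P_j$, which has probability $u^{k-1}$. Independently of this, each other edge of $P$ is still unrevealed with probability $v:=u^k$. An edge through $j$ which meets exactly $i$ edges of $P$ other than $P_j$ is therefore still possible with conditional probability at most $v^i$. Here $i\leq d$, and there are $O(m^i)$ such edges. Hence, given that $j$ comes first, the expectation of $N_j$ is at most $\deg(j)v^d+C(1+mv)^{d-1}$, with $C=C(d)$.

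The average degree is at most $n/m$. Applying Jensen's inequality twice, we bound the entropy by
\begin{multline*}
m\int_0^1\log\Big(\frac nm\,v^d+C(1+mv)^{d-1}\Big)\,dv\\
\leq\ m\log\frac nm-dm+\int_0^m\log\Big(1+\frac{2C(1+x)^{d-1}}{x^d}\Big)\,dx.
\end{multline*}
The last integral is $O(\log m)$. By assumption the entropy is at least $dm\log m-dm-K\log m$. Thus $m\log(n/m^k)\geq-O(\log m)$. In particular $n>m^k/2$, so $n$ is the number of edges.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We begin with Theorem~\ref{th:uniform}, which does not use Section~\ref{sec:random}.

\subsection{Proof of Theorem~\ref{th:uniform}}
Let $\BB$ consist of the faces of $\K_X$ obtained by choosing $q$ faces of a Tverberg partition and labelling them bijectively by $G$. Then $|\BB|\leq\Tv(a)\,r!/s!$, and $|J|\geq|X|-sk=M+1$ for $J\in\BB$. So it suffices to derive a contradiction from $|\BB|<\kappa_q^{M+1}$.

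\emph{Step 1: the fixed labels.} Let $\K$ be the join of $|X|$ copies of $G\sqcup\{1,\dots,s\}$, where $G$ fixes the new labels. Define $v_1,\dots,v_s$ in the same way as the $v_g$, and put $A':=(v_i-\bar v)_{1\leq i\leq s}$. The support of a zero of $(A,A')$ is a labelled Tverberg partition. Hence $\|(A,A')\|\geq\varepsilon>0$ on the sub-complex $\K'$ of all other faces. Let $D$ be the cube $[-2/\varepsilon,2/\varepsilon]^{sk}$.

For $y=(y_1,\dots,y_s)\in D$, with $y_i\in\R^k$, set $y_0:=-\frac1q(y_1+\dots+y_s)$ and
\[
f_{j,i}(y):=\langle y_i,\widehat a(j)\rangle+c_{j,i},\qquad
\omega_{j,i}:=\prod_{i'\neq i}\max\{0,f_{j,i}-f_{j,i'}\}\qquad(j\in X,\ 0\leq i\leq s).
\]
The constants $c_{j,i}\in[0,1]$ are chosen linearly independent over the field generated by the coordinates of the points $a(j)$. Let $I_j(y)$ be the set of indices $i$ which maximise $f_{j,i}(y)$. Then $\omega_{j,i}(y)>0$ exactly when $I_j(y)=\{i\}$. Since $qy_0+y_1+\dots+y_s=0$, we have
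\begin{equation}\label{eq:winner}
\langle y_i,\widehat a(j)\rangle\geq-1\qquad\text{for }i\in I_j(y).
\end{equation}

\emph{Step 2: the labels in $G$.} The sets $I_j(y)$ and the faces of $D$ define a polytopal subdivision of $D$. Suppose that on a cell there are $m$ vertices $j$ with $|I_j|\geq2$, and choose one equation $f_{j,i}=f_{j,i'}$ for each. By the choice of the constants, the linear parts of these equations are independent. So the cell has dimension at most $sk-m$.

Let $Z$ be the sub-complex on which all $\omega_{j,i}$ with $i\geq1$ vanish. For a cell $\tau$ of $Z$ let $L(\tau)$ be the set of $j$ with $I_j=\{0\}$ on its relative interior. Every other $j$ has $|I_j|\geq2$, so $|L(\tau)|\geq M+1+\dim\tau$. These sets grow with $\tau$, and Theorem~\ref{th:avoid} provides a map $\Lambda\colon E\times Z\to\K_X$.

\emph{Step 3: the contradiction.} Let $\rho$ retract a neighbourhood of $Z$ onto $Z$. Let $\chi\colon D\to[0,1]$ be continuous, equal to $1$ on $Z$, and supported in this neighbourhood. For $(x,y)\in E\times D$ consider the vector with entries
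\[
\lambda_{j,i}=\omega_{j,i}(y)\quad(1\leq i\leq s),\qquad
\lambda_{j,g}=\chi(y)\,\omega_{j,0}(y)\,\Lambda(x,\rho(y))_{j,g}\quad(g\in G).
\]
It is non-zero both for $y\notin Z$ and for $y\in Z$. Dividing by its sum gives an equivariant map $\lambda\colon E\times D\to\K$. As $\Lambda$ avoids $\BB$, the image lies in $\K'$.

By~\eqref{eq:winner} we have $\langle y,A'(\lambda(x,y))\rangle\geq-1$. Suppose that $y\in\partial D$, $A(\lambda)=0$, and $A'(\lambda)$ is a negative multiple of $y$. Then $\|A'(\lambda)\|\leq1/\|y\|<\varepsilon$, which is impossible. So Lemma~\ref{lem:BU}, with $u(y)=y$, yields a zero of $(A,A')$ on $\K'$, a contradiction.\qed

\subsection{Proof of Corollary~\ref{cor}}
The inequality $q!\leq\mathrm e\sqrt q\,(q/\mathrm e)^q$ gives
\[
\kappa_q^{\,q-1}\ \geq\ (q-1)!/\sqrt q\ \geq\ (r-1)!\,r^{-s-1/2}.
\]
By Theorem~\ref{th:uniform}, $\Tv_r(d)\geq\kappa_q^{(q-1)k}/r!\geq((r-1)!)^dr^{-(s+1/2)k-1}$. Since $k\geq2$, and $s=O(r^{0.525})$ by~\cite{BHP}, all claims follow.\qed

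\subsection{Completing the packings}
We return to the notation of Section~\ref{sec:random}. For a chamber $\Gamma$ let $\mathcal T(\Gamma)$ be the set of Tverberg partitions which have all but at most $b$ members of $\pi(\Gamma)$ among their faces.

\begin{proposition}\label{prop:complete}
If statements {\rm(1)} and {\rm(2)} of Lemma~\ref{lem:random} hold, then some chamber $\Gamma$ satisfies $|\mathcal T(\Gamma)|\geq(q!)^dr^{-O(1)}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the configuration complex.} Let $\PP$ be the space of tuples $(x_1,\dots,x_s)$ of points of $\Delta_N$ with pairwise disjoint supports and a common image under $a$. Let $\zeta\colon\PP\to\R^d$ assign this image. Since $a$ is affine, $\PP$ is a polytopal complex whose open cells are obtained by prescribing the supports $F_1,\dots,F_s$. Such a cell $\Xi$ is cut out of an open product of simplices by $d(s-1)$ linear equations, so $\dim\Xi\geq\sum_i|F_i|-sk+d$. The set $L_\Xi:=X\setminus\bigcup_iF_i$ of unused vertices therefore satisfies
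\begin{equation}\label{eq:unused}
|L_\Xi|\ \geq\ M+1+d-\dim\Xi.
\end{equation}

For a chamber $\Gamma$ let $\PP_\Gamma$ be the sub-complex of those tuples for which there are disjoint non-empty families $\pi_1,\dots,\pi_s\subseteq\pi(\Gamma)$ with $\supp x_i\subseteq\bigcup\pi_i$. At least $t-2(t-s)$ of these families consist of a single simplex, whose image then contains $\zeta(x_1,\dots,x_s)$. Let $\PP'$ be the union of all $\PP_\Gamma$, and let $\PP''$ be the union over the boundary chambers. Lemma~\ref{lem:random}(2) and Lemma~\ref{lem:geometry}(2) show that
\begin{equation}\label{eq:boundary}
\zeta(\PP'')\cap Q=\emptyset.
\end{equation}

\emph{Step 2: a section over $D$.} For a region $R\subseteq D$ let $\Pi_R$ be the intersection of the packings $\pi(\Gamma)$ with $R\subseteq\overline\Gamma$. Let $\mathscr C_R$ be the space of $s$-tuples of probability vectors on $\Pi_R$ with pairwise disjoint supports. By B\'ar\'any, Shlosman and Sz\H ucs~\cite{BSS}, this deleted product is $(|\Pi_R|-s-1)$-connected, and hence $d$-connected by Lemma~\ref{lem:random}(1). Also $\mathscr C_{R'}\subseteq\mathscr C_R$ whenever $R'\subseteq\overline R$. By induction on the dimension of the regions we obtain a continuous map $z\mapsto(\nu_1^z,\dots,\nu_s^z)$ on $D$ which sends each $\overline R$ into $\mathscr C_R$.

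For $\sigma\in H_z$ let $x_\sigma(z)$ be the point of the face $\sigma$ with image $z$, and set
\[
\phi(z):=\Big(\sum_\sigma\nu_i^z(\sigma)\,x_\sigma(z)\Big)_{1\leq i\leq s}.
\]
Then $\phi\colon(D,\partial D)\to(\PP',\PP'')$ is continuous and $\zeta\circ\phi=\mathrm{id}$. By cellular approximation, $\phi$ is homotopic through maps of pairs to a map $\psi$ into the $d$-skeleton of $\PP'$.

\emph{Step 3: sharing the vertices.} Let $Z$ be the barycentric subdivision of this skeleton. To a simplex $\tau=(\Xi_0<\dots<\Xi_l)$ of $Z$ assign $L(\tau):=L_{\Xi_0}$. These sets grow with $\tau$. Since $l\leq d-\dim\Xi_0$, inequality~\eqref{eq:unused} gives $|L(\tau)|\geq M+1+\dim\tau$.

We use the geometric form of the Alexander--Whitney diagonal. Write a point of $\tau$ as $\xi=\sum_i\theta_i\widehat\Xi_i$, where $\widehat\Xi_i$ is the barycentre of $\Xi_i$. Put $\Theta_i:=\min\{\frac12,\theta_0+\dots+\theta_i\}$ and $\Theta_{-1}:=0$, and define
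\[
\xi^-:=2\sum_i(\Theta_i-\Theta_{i-1})\,\widehat\Xi_i,\qquad \xi^+:=2\xi-\xi^-.
\]
Both points lie in $\tau$ and depend continuously on $\xi\in Z$. If $i$ is the first index with $\Theta_i=\frac12$, then $\xi^-$ lies in the closed cell $\Xi_i$, and $\xi^+$ lies in the simplex $\tau^+=(\Xi_i<\dots<\Xi_l)$. Thus the supports of $\xi^-$ are disjoint from $L(\tau^+)$.

\emph{Step 4: many completions.} Let $\BB$ be the family of faces of $\K_X$ whose $q$ sets, together with the $s$ supports of some point of $\PP'$, form a Tverberg partition. It is $G$-invariant, and its members have at least $M+1$ vertices. Suppose that $|\BB|<\kappa_q^{M+1}$, and take $\Lambda$ from Theorem~\ref{th:avoid}. For $(x,y)\in E\times D$ put
\[
\lambda:=\Lambda(x,\psi(y)^+),\qquad \Phi(x,y):=\big(A(\lambda),\ \zeta(\psi(y)^-)-z(\lambda)\big)\in W\oplus\R^d.
\]
At a zero of $\Phi$ the support of $\lambda$ would belong to $\BB$, by Step~3. So $\Phi$ has no zero.

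Fix $z_0\in Q$ and let $u(y):=\zeta(\psi(y)^-)-z_0$ for $y\in\partial D$. On $\partial D$ the maps $\psi(\cdot)^-$ and $\phi$ are homotopic inside $\PP''$. By~\eqref{eq:boundary}, and since $z_0$ is interior to $D$, the map $u$ has degree one. If $A(\lambda)=0$, then $z(\lambda)\in Q$. If moreover $\Phi_2(x,y)$ were a negative multiple of $u(y)$, then $\zeta(\psi(y)^-)$ would lie on the segment $[z_0,z(\lambda)]\subseteq Q$, contrary to~\eqref{eq:boundary}. Hence Lemma~\ref{lem:BU} gives a zero of $\Phi$. This contradiction proves
\[
|\BB|\ \geq\ \kappa_q^{M+1}\ \geq\ (q!)^kr^{-O(1)}.
\]

\emph{Step 5: forgetting the labels.} A member of $\BB$ comes from a point of some $\PP_\Gamma$, with supports $F_1,\dots,F_s$, and from a Tverberg partition containing these faces. At most $d$ of the $F_i$ have fewer than $k$ vertices. So all but at most $2(t-s)+d=b$ members of $\pi(\Gamma)$ occur among the $F_i$, and the partition belongs to $\mathcal T(\Gamma)$. Given $\Gamma$ and the partition, there are thus $r^{O(1)}$ choices for the set $\{F_1,\dots,F_s\}$, and $q!$ labellings of the other faces. Therefore $|\BB|\leq q!\,r^{O(1)}\sum_\Gamma|\mathcal T(\Gamma)|$. There are $r^{O(1)}$ chambers, and the proposition follows.
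\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
By Theorem~\ref{th:Tverberg} we may assume that $r$ is large, since finitely many values $r\geq2$ are covered by increasing $C_d$. Write $(r)_t:=r(r-1)\cdots(r-t+1)$.

\emph{Step 1: a packing with many completions had many alternatives.} Suppose that the three statements of Lemma~\ref{lem:random} hold, and let $\Gamma$ be the chamber of Proposition~\ref{prop:complete}. For each partition in $\mathcal T(\Gamma)$ choose a common point $z$ of the images of its faces. Record the region of $z$, together with all faces which are not members of $H_z^\circ$ contained in $Y_t$. The recorded faces are
\begin{compactitem}[\quad --]
\item all but at most $b$ members of $\pi(\Gamma)$,
\item at most $kb$ faces meeting the remaining members of $\pi(\Gamma)$, and
\item at most $d$ faces which are not in $H_z^\circ$, by~\eqref{eq:gp}.
\end{compactitem}
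So there are $r^{O(1)}$ possible records, and one of them occurs at least $(q!)^dr^{-O(1)}$ times.

For this record the other faces form a perfect matching, by members of $H_z^\circ$, of one fixed subset of $Y_t$. This subset has $km$ vertices with $m=q-O(1)$. By Lemma~\ref{lem:entropy}, $Y_t$ contains at least $q^k(1-O(\log r/r))$ members of $H_z^\circ$. Since $|\pi(\Gamma)\setminus H_z|\leq b$, Lemma~\ref{lem:random}(2) gives
\[
n_t(\Gamma)\ \geq\ q^k\big(1-O(\log r/s)\big).
\]
Now $|Y_i|=k(r-i)-d$, so Lemma~\ref{lem:random}(3) yields $n_i(\Gamma)\geq(r-i)^k(1-O(\log r/s))$ for all $i\leq t$. Multiplying $t=O(s)$ of these inequalities, we obtain
\begin{equation}\label{eq:rich}
n_0(\Gamma)\,n_1(\Gamma)\cdots n_{t-1}(\Gamma)\ \geq\ r^{-K}\,(r)_t^{\,k},
\end{equation}
where $K$ depends only on $d$.

\emph{Step 2: double counting.} Let $S$ be the sum of $|\mathcal T(\Gamma)|$ over all chambers satisfying~\eqref{eq:rich}. By Step~1 and Lemma~\ref{lem:random},
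\[
\EE S\ \geq\ (q!)^dr^{-O(1)}.
\]
For an upper bound, fix a chamber $\Gamma$ and a Tverberg partition $P$. A possible outcome $(\sigma_1,\dots,\sigma_t)$ of the greedy process determines the numbers $n_i$ and has probability $1/(n_0\cdots n_{t-1})$. If it satisfies~\eqref{eq:rich}, this probability is at most $r^K(r)_t^{-k}$. At most $r^{O(1)}(r)_t$ outcomes have all but at most $b$ entries in $P$. Summing over $\Gamma$ and $P$ gives
\[
\EE S\ \leq\ \Tv(a)\,r^{O(1)}\,(r)_t^{-d}.
\]
Finally $(r)_t\geq r!/q!$, because $t\geq s$. Comparing the two estimates, we conclude that
\[
\Tv(a)\ \geq\ (r!)^d\,r^{-O(1)}.
\]
This proves Theorem~\ref{th:main}.\qed

\end{document}
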